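\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qu}[thm]{Question}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tG}{\widetilde{\mathcal{G}}}
\newcommand{\ol}{\overline}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}

\title[Irreducibility with $\rho<0$]{Irreducibility of Brill--Noether loci with $\rho<0$\\ via sorting Weierstrass tails}
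\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pflueger showed that the moduli space of linear series $\mathcal{G}^r_{g,d}\to\mathcal{M}_g$ has a generically finite component of the expected relative dimension $\rho$ when $0>\rho\geq -g+3$. We prove that this component is unique when $\rho\geq-\frac13g+1$, and that the Brill--Noether locus $\mathcal{M}^r_{g,d}$ is then irreducible. Uniqueness fails at $\rho=-\frac12g$, so this range has the optimal order of growth. As an application, we determine the irreducible components of the locus of Brill--Noether special curves for all $g\geq15$. The proof degenerates an arbitrary component to a rational curve with elliptic and Weierstrass tails, and connects the resulting limit linear series by a sorting procedure on Young diagrams.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cG^r_{g,d}\to\cM_g$ be the moduli space of smooth curves of genus $g$ with a linear series of rank $r$ and degree $d$. Its image is the \emph{Brill--Noether locus} $\cM^r_{g,d}$, and each of its components has relative dimension at least
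$$\rho=\rho(g,r,d)=g-(r+1)(g-d+r).$$
Call a component \emph{dimensionally proper} if it has relative dimension $\rho$ and generic fiber dimension $\max\{0,\rho\}$. For $\rho\geq0$, classical Brill--Noether theory says that there is exactly one such component. Pflueger \cite[Theorem A]{pfl} extended the existence half of this statement to $\rho\geq-g+3$, and asked what can be said about irreducibility \cite[Question 1.2]{pfl}. This paper extends the uniqueness half to a range that is also linear in $g$.

\begin{mainthm}\label{thm:A}
Let $r+1,\,g-d+r\geq2$, and suppose that
$$0>\rho(g,r,d)\geq-\tfrac13g+1.$$
Then $\cG^r_{g,d}$ has exactly one dimensionally proper component. It is generically smooth, and it maps onto $\cM^r_{g,d}$. In particular, $\cM^r_{g,d}$ is irreducible of codimension $-\rho$.
\end{mainthm}

We deduce this from a statement with no hypothesis on $\rho$.

\begin{mainthm}\label{thm:B}
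Let $g\geq3$ and $r+1,\,g-d+r\geq2$. At most one component of $\cG^r_{g,d}$ has image of codimension at most $\frac13g-1$ in $\cM_g$. Such a component is dimensionally proper and generically smooth.
\end{mainthm}

A locus $\cM^r_{g,d}$ with $2\leq d\leq g-1$ and $\rho<0$ is called \emph{expected maximal} if $\rho(g,r,d+1)\geq0$ and $\rho(g,r-1,d-1)\geq0$. For these loci $-\rho$ can have order $\sqrt g$.

\begin{maincor}\label{cor:C}
For $g\geq15$, the irreducible components of the locus of curves in $\cM_g$ that carry a linear series with $\rho<0$ are exactly the expected maximal Brill--Noether loci.
\end{maincor}

We work over $\mathbb{C}$; the results follow over every algebraically closed field of characteristic $0$. A ``subvariety'' of a moduli stack is a closed irreducible reduced substack. Relative dimension means the difference of dimensions, and may be negative. Homology has rational coefficients. We write $a=r+1$ and $b=g-d+r$ throughout.

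\subsection{Some remarks on the main theorems}

The coefficient $\frac13$ cannot be replaced by any number greater than $\frac12$. Indeed, let $g=4m-4$ with $m\geq3$, and let $(r,d)=(2,2m)$, so that $\rho=-\frac12g$. Nodal plane curves give one dimensionally proper component \cite{sernesi}. Degree $m$ covers of a conic give a second: they form a generically finite family of dimension $2g+2m-5=3g-3+\rho$, and a general one is unobstructed because $h^1(4g^1_m)=0$ \cite{bal89}. This threshold for $r=2$ was found by Haburcak and Teixidor i Bigas \cite{ht}.

Uniqueness identifies components built by different methods. For example, if $r\geq4$, the range of Theorem \ref{thm:A} lies inside the range $(r+2)(d-r-1)\geq r(g-1)$, where Ballico \cite{bal21} constructs regular components of the Hilbert scheme with the expected number of moduli. So in these cases a general member of Pflueger's component is very ample, as asked in \cite[Question 1.10]{pfl}.

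\subsection{Background}

For $\rho\geq0$, uniqueness is due to Fulton--Lazarsfeld and Gieseker \cite{fl,gieseker} when $\rho>0$, and to Eisenbud--Harris \cite{eh87} when $\rho=0$. Eisenbud and Harris also treated $\rho=-1$ \cite{eh89}. Steffen \cite{steffen} proved that every component of $\cM^r_{g,d}$ has codimension at most $\max\{0,-\rho\}$. With \cite{eh89} and work of Edidin \cite{edidin}, this gives equidimensionality of $\cM^r_{g,d}$ for $\rho=-2$, and for $\rho=-3$ and $g\geq12$. Irreducibility for $r\leq2$ can be studied through Hurwitz spaces and Severi varieties; see \cite{ht}, which also gives reducible examples in higher rank. Another proof of existence, in nearly the range of \cite[Theorem A]{pfl}, is in \cite{teixidor}. For a survey see \cite{vogt}.

\subsection{Tails and sorting}

An existence proof may choose its own degeneration. A uniqueness proof must find one in the closure of an unknown component. Like \cite{eh89,edidin}, we do this using the cohomology of moduli spaces.

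Section \ref{sec:tails} shows that a subvariety of $\cM_g$ of small codimension acquires tails of genus $3$. Section \ref{sec:drop} shows that such a tail can always absorb one unit of the codimension. By iterating, we reach curves on which limit linear series have the expected dimension (Section \ref{sec:lls}).

The uniqueness argument itself occupies the remaining sections. In Section \ref{sec:star} we specialize to a rational curve with elliptic tails and exactly $-\rho$ tails of genus $2$ attached at Weierstrass points. A single tail of the latter kind is the key degeneration in \cite{eh89}. The resulting limit linear series are described by ways of building the $a\times b$ rectangle from single boxes and three-box bricks. Section \ref{sec:sort} shows that they all belong to one component.

\subsection{A further question}

We have not been able to close the gap between $\frac13$ and $\frac12$.

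\begin{qu}
Does Theorem \ref{thm:A} hold whenever $0>\rho>-\frac12g$?
\end{qu}

The sorting procedure needs only $g+2\rho\geq\max\{a,b\}+3$. The bottleneck is Theorem \ref{thm:degen}, where $\frac13$ enters twice: in the range of Harer stability, and because each unit of codimension costs a tail of genus $3$.

\section{Existence of tails of genus $3$}\label{sec:tails}

\subsection{Classes of subvarieties}

\begin{lemma}\label{lem:pencil}
Let $C$ be a nonhyperelliptic curve of genus $g$, let $H=H^0(K_C)$, and let $N\subseteq H^0(K_C^2)$ have dimension at most $g-2$. There are $\omega,\omega'\in H$ such that $\omega H+\omega'H$ has dimension $2g-1$ and meets $N$ trivially.
\end{lemma}

\begin{proof}
A nonzero quadratic differential is divisible by only finitely many elements of $\PP H$. Since $\dim\PP N<\dim\PP H$, a general $\omega$ has $\omega H\cap N=0$. Its divisor $D$ consists of $2g-2$ points in linearly general position in a hyperplane, so a nonzero element of $H/\omega$ vanishes at no more than $g-2$ of them. Multiplication therefore defines a morphism
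$$\PP(H/\omega)\times\PP(H/\omega)\to\PP H^0(K_C^2|_D).$$
It is finite, because $\cO(1,1)$ is ample. The space $N$ injects into $H^0(K_C^2|_D)$, and the preimage of $\PP N$ has dimension less than $g-2$. Choose $\omega'$ outside the first projection of this preimage.
\end{proof}

Let $\cC^n_g$ be the $n$th fiber power of the universal curve over $\cM_g$.

\begin{lemma}\label{lem:class}
A subvariety $B\subseteq\cC^n_g$ of codimension $c\leq g-3$ has nonzero class in $H^{2c}(\cC^n_g)$.
\end{lemma}

\begin{proof}
Multiplying by a power of a relatively ample class and pushing forward to $\cM_g$, we reduce to $n=0$. If $[B]=0$, then the class of the closure $\ol B\subseteq\ol{\cM}_g$ is pushed forward from the normalizations of the boundary divisors \cite[8.2.8]{deligne}. The Hodge class $\lambda_g\lambda_{g-1}$ vanishes on these \cite{faber}. So it suffices to show that
\begin{equation}\label{eq:integral}
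\int_{\ol B}\lambda_g\lambda_{g-1}\lambda_1^{g-2-c}>0.
\end{equation}
The Hodge metric is good in the sense of Mumford \cite{mumford}, so this number is the integral of the corresponding Chern forms over the smooth locus of $B$.

Fix $[C]\in\cM_g$ and an orthonormal basis $e_1,\dots,e_g$ of $H=H^0(K_C)$. Regard a quadratic differential $q$ as a $(1,0)$-covector, and put $|q|^2=\sqrt{-1}\,q\wedge\ol q$. Up to a positive constant, the curvature matrix of the Hodge bundle is $\Theta_{ij}=\sum_l(e_ie_l)\wedge\ol{(e_je_l)}$. For $J\subseteq\{1,\dots,g\}$, Wick's formula shows that the principal minor $\det(\sqrt{-1}\,\Theta_{ij})_{i,j\in J}$ is the Gaussian average, over $\omega\in H$, of
$$\bigwedge_{j\in J}|\omega e_j|^2.$$
The $m$th Chern form is a positive multiple of the sum of these minors over $|J|=m$. The integrand in \eqref{eq:integral} is thus an average of products of forms $|q|^2$, and is nonnegative on $B$.

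A general $[C]\in B$ is nonhyperelliptic, since $c\leq g-3$. By Noether's theorem the first Chern form is positive definite there. Apply Lemma \ref{lem:pencil} to the conormal space of $B$. It shows that one of the products occurring in the form $c_g\wedge c_{g-1}$ has nonzero restriction to $B$. So the integrand is positive at $[C]$.
\end{proof}

\subsection{An application of Harer stability}

Let $\Gamma^m_g$ be the mapping class group of a closed genus $g$ surface with $m$ ordered marked points, and let $\Gamma^m_{h,1}$ be the same group for a genus $h$ surface with one boundary circle. We use Harer's stability theorem in the range due to Boldsen and Randal-Williams: for $h<g$, the map $\Gamma^m_{h,1}\to\Gamma^m_g$ has vanishing relative homology in degrees at most $\frac23h$. See \cite[Theorems 1.1 and 1.2]{wahl} and the discussion of punctures following them.

Put $h=g-3$. Let $\cY\subseteq\cC^{n+1}_h$ be the open locus of $(Y,x_1,\dots,x_n,x)$ such that $x\neq x_i$ for all $i$.

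\begin{prop}\label{prop:tail}
Let $B\subseteq\cC^n_g$ be a subvariety of codimension $c$, where $1\leq c\leq\frac13g-1$. For every $(T,p)\in\cM_{3,1}$ there is a point of $\cY$ such that $(Y\cup_{x=p}T,x_1,\dots,x_n)$ is a limit of points of $B$.
\end{prop}

\begin{proof}
Let $\cY'\to\cY$ be the bundle of nonzero tangent vectors at $x$. Let $\Sigma\subset\Sigma_g$ be a subsurface of genus $h$ with one boundary circle. Then $\cY'$ is homotopy equivalent to the homotopy quotient of $(\operatorname{int}\Sigma)^n$ by $\operatorname{Diff}(\Sigma,\partial\Sigma)$, and $\cC^n_g$ is the homotopy quotient of $\Sigma_g^n$ by $\operatorname{Diff}^+(\Sigma_g)$. The inclusion gives a homotopy class $\iota:\cY'\to\cC^n_g$.

Stratify both homotopy quotients by which of the $n$ points coincide. The inclusion respects the strata and their normal bundles. On a stratum with $m$ distinct points it is the map of classifying spaces induced by $\Gamma^m_{h,1}\to\Gamma^m_g$. By stability and the Gysin sequences, $\iota$ has vanishing relative homology in degrees at most $\frac23h$. In particular it is surjective on $H_{2c}$. By Lemma \ref{lem:class}, there is a compact $K\subseteq\cY'$ on which $\iota^*[B]\neq0$.

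Over $K$, choose continuously varying local coordinates at $x$, normalized by the tangent vector. For all small $t\neq0$, plumbing with $T$ with parameter $t$ gives a map $K\to\cC^n_g$ in the class $\iota|_K$. Its image must meet $B$. Let $t\to0$ and use the compactness of $K$.
\end{proof}

\section{Lowering the codimension}\label{sec:drop}

Let $\cN\subseteq\cM_{3,1}$ be the open locus of $(T,p)$ with $K_T\not\sim4p$. Its complement has codimension $2$ and is finite over $\cM_3$.

\begin{lemma}\label{lem:genus3}\leavevmode
\begin{enumerate}
\item Any two points of $\cN$ lie on an irreducible complete curve in $\cN$.
\item The fibers of $\cN\to\cM_3$ carry no holomorphically varying projective connection.
\end{enumerate}
\end{lemma}

\begin{proof}
The boundary of the Satake compactification of $\cM_3$ has codimension $2$. So there is an irreducible complete curve in $\cM_3$ through the two underlying curves and a general third one. The projective surface above it has only finitely many points outside $\cN$. This gives (1).

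Part (2) is known; compare the result of Zhao recalled in \cite[\S1]{serandour}. Here is a proof. Such a connection would extend to $\cM_{3,1}$ by Hartogs' theorem. Subtracting the Bergman projective connection gives a family of quadratic differentials, that is, a holomorphic $1$-form, on Torelli space. Under a change of homology basis, this form changes by a fixed nonzero multiple of $d\log\det(C\tau+D)$, where $\tau$ is the period matrix. This follows from the transformation law of the Bergman kernel and Rauch's formula \cite{fay}. We would obtain a holomorphic connection on the Hodge line bundle of $\cM_3$. That is impossible, since this bundle has positive degree on complete curves.
\end{proof}

The next proposition is closely related to Keel's observation \cite{keel} that the relative dualizing sheaf of $\ol{\cM}_{g,1}\to\ol{\cM}_g$ is not semiample in characteristic $0$ for $g\geq3$.

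\begin{prop}\label{prop:nonproduct}
Let $h\geq2$, and let $B\subsetneq\cM_{h+3,n}$ be a subvariety. The preimage of $\ol B$ under the gluing map $\cM_{h,n+1}\times\cN\to\ol{\cM}_{h+3,n}$ is not of the form $B_0\times\cN$ with $B_0$ nonempty.
\end{prop}

\begin{proof}
Suppose that it is. Then $B_0$ has the same positive codimension as $B$. Fix a general point $(Y,x_1,\dots,x_n,x)$ of a component of $B_0$.

\emph{Step 1: plumbing charts.} Take a versal deformation of $(Y,x_1,\dots,x_n)$ with parameter $v$, and a fiberwise coordinate $\zeta$ near $x$. Placing the last marked point at $\zeta=s$ gives a chart $(v,s)$ on $\cM_{h,n+1}$. Given $(T,p)\in\cN$, take a versal deformation with parameter $u$, and a fiberwise coordinate $z$ centered at $p$. The plumbing $(\zeta-s)z=t$ gives a chart $(v,s,u,t)$ on $\ol{\cM}_{h+3,n}$.

Every change of $z$ is a composite of the following three kinds, with coefficients holomorphic in $u$. We list the effect of each on the chart.
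\begin{enumerate}
\item[(i)] If $z'=\gamma z$, then $t'=\gamma t$ and nothing else changes.
\item[(ii)] If $1/z'=1/z-\alpha$, then $s'=s+\alpha t$ and nothing else changes.
\item[(iii)] If $z'=z+\beta z^3+O(z^4)$, then modulo $t^3$ we have $u'=u$, $t'=t$, and $(v',s')=(v,s)+\beta t^2\xi$. Here $\xi$ is a fixed nonzero multiple of the Schiffer variation at $\zeta=s$.
\end{enumerate}
The first two are immediate. For (iii), put $w=\zeta-s$ and $w'=t/z'$. On a fixed annulus, $w'=w-\beta t^2/w+O(t^3)$. Glue the $w'$-disc into $Y_v$ in place of the $w$-disc. This gives a pointed curve with coordinates $(\tilde v,\tilde s)=(v,s)+\beta t^2\xi+O(t^3)$, and our plumbed curve is exactly its plumbing with $T_u$ by $w'z'=t$. On the new curve we may write $\zeta-\tilde s=\gamma w'(1+t^2\phi)$, where $\gamma=1+O(t^2)$ is independent of $w'$ and $\phi$ is divisible by $w'$. Put $z''=z'/(1+t^2\phi)$. Then $(\zeta-\tilde s)z''=\gamma t$, and $z''=z'+O(t^3)$ on a fixed annulus in $T_u$. Modulo $t^3$, the new chart coordinates are therefore $(\tilde v,\tilde s,u,\gamma t)$, as claimed.

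\emph{Step 2: averaging.} Choose coordinates $(\bx,\by)$ on the $(v,s)$-space, centered at the base point, such that $B_0=\{\by=0\}$. Let $y$ be one of the entries of $\by$. As sets, $\ol B\cap\{t=0\}=\{\by=t=0\}$. So $\pi=(\bx,u,t)$ makes the germ of $\ol B$ a finite branched cover of a polydisc. The average of $y$ over its fibers is a holomorphic function
$$\ol y=t\,y_1(\bx,u)+t^2y_2(\bx,u)+\cdots.$$
We claim that under a change of kind (iii),
\begin{equation}\label{eq:average}
y_1'=y_1,\qquad y_2'=y_2+\beta\,(\xi y)|_{\by=0}.
\end{equation}
Write $\pi'=\pi+t'^2\delta$, where $\delta$ is holomorphic and its last entry is divisible by $t$. For small $\eta$, let $M(\sigma,\eta)$ be the average of $y$ over the fiber of $\pi+\eta\delta$ above a point $\sigma$. This is holomorphic. It vanishes when the last coordinate $\sigma_t$ of $\sigma$ does, since that fiber then lies in $\{t=0\}$. The average of $y$ over $\pi'^{-1}(\sigma)$ is
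$$M(\sigma,\sigma_t^2)=M(\sigma,0)+O(\sigma_t^3).$$
Since $y'=y+\beta t^2\,\xi y+O(t^3)$, this proves \eqref{eq:average}.

\emph{Step 3: the contradiction.} Suppose first that $\partial/\partial s$ is not tangent to $B_0$. We may take the entries of $\bx$ to be functions of $v$, and take $y=s-\varphi(v)$. At $\bx=0$, the three kinds of change send $y_1$ to
$$y_1/\gamma,\qquad y_1+\alpha,\qquad y_1.$$
A general $T$ has $(T,p)\in\cN$ for all $p$. On such a curve, $y_1$ defines a holomorphic affine connection. This contradicts $\deg K_T\neq0$.

Suppose instead that $\partial/\partial s$ is tangent to $B_0$, at the base point and hence nearby. We may take $s$ to be an entry of $\bx$, and all other entries of $\bx$ and $\by$ to be functions of $v$. The covector $dy$ is a nonzero quadratic differential on $Y$, with at most simple poles at the $x_i$. After moving $x$, it does not vanish at $x$. So $\kappa=\xi y$ is nonzero at the base point.

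A change of kind (i) divides $y_j$ by $\gamma^j$. One of kind (ii) fixes $y_1$ and sends $y_2$ to $y_2-\alpha\,\partial_sy_1$. Evaluate at $\bx=0$ from now on. The covector $\partial_sy_1\,dz$ at $p$ is independent of $z$, so it defines a holomorphic $1$-form on the fibers of $\cN\to\cM_3$. Expand this form at $p$ as $(\omega_0+\omega_1z+\cdots)dz$, so that $\omega_0=\partial_sy_1$. A change of kind (ii) sends $\omega_1$ to $\omega_1-2\alpha\omega_0$. Hence the three kinds of change send $S=y_2-\frac12\omega_1$ to
$$S/\gamma^2,\qquad S,\qquad S+\kappa\beta.$$
The Schwarzian derivative of a change of kind (iii) is $6\beta$ at $p$. So a constant multiple of $S$ is a projective connection, contrary to Lemma \ref{lem:genus3}(2).
\end{proof}

\begin{thm}\label{thm:degen}
Fix dense open subsets $\cU_{h,m}\subseteq\cM_{h,m}$ for all $h\geq3$ and $m\geq0$. Let $B\subseteq\cM_{g,n}$ be a subvariety of codimension $c\leq\frac13g-1$. Then $\ol B$ contains a curve of compact type whose components, marked at their special points, are one member of some $\cU_{h,m}$, at most $c$ members of $\cN$, and smooth rational curves.
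\end{thm}

\begin{proof}
We induct on $c$; the case $c=0$ is clear. Let $c\geq1$ and $h=g-3$. Let $D\subseteq\cY\times\cN$ be the locus of glued curves that are limits of points of $B$. It is nonempty by Proposition \ref{prop:tail}. It has pure codimension $c$, being cut out by $t=0$.

We claim that there are a complete curve $\Lambda\subseteq\cN$, a stratum $\cM_{h,m}$ of $\cY$ given by a pattern of coincidences among the $x_i$, and a subvariety $B'\subseteq\cM_{h,m}$ of codimension at most $c-1$, such that $B'$ lies in the image of $D\cap(\cY\times\Lambda)$.

Suppose first that $D=B_0\times\cN$ for some $B_0$. By Proposition \ref{prop:nonproduct}, $B_0$ lies in the union of the diagonals. Any component of $B_0$ then has codimension less than $c$ in the stratum containing its generic point, and any $\Lambda$ will do.

Otherwise, some component of $D$ has image of codimension less than $c$ in $\cY$. Let $(y,T)$ be a general point of this component. The points of $\cY$ whose fiber in $D$ is all of $\cN$ have codimension at least $c$, so there is $T'\in\cN$ with $(y,T')\notin D$. Take $\Lambda$ irreducible through $T$ and $T'$. Then $D\cap(\cY\times\Lambda)$ has dimension at least $\dim\cY+1-c$ at $(y,T)$, and this point is isolated in its fiber over $\cY$. So the image contains a subvariety of codimension at most $c-1$. Intersecting with the stratum containing its generic point proves the claim.

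Every member of $B'$ can thus be made into a member of $\ol B$ by attaching a tail from $\Lambda$ at the last marked point, and rational trees at the points where several $x_i$ coincide. The choices range over a proper space, so the same holds for every member of $\ol{B'}$. Since $c-1\leq\frac13h-1$, the inductive hypothesis applies to $B'$, and the theorem follows.
\end{proof}

\section{Limit linear series on tame curves}\label{sec:lls}

In Sections \ref{sec:lls} through \ref{sec:sort} we fix $g,r,d$ with $r\geq2$ and $b\geq2$. We allow auxiliary marked points carrying no conditions; these do not change the set of components of $\cG^r_{g,d}$.

\subsection{Limits of a component}

For a stable dual tree $\Gamma$, put $\cM_\Gamma=\prod_v\cM_{g_v,n_v}$. A \emph{profile} assigns a ramification sequence to each side of each node, subject to the compatibility inequalities of \cite{eh86}. The limit linear series with exactly this ramification form a product $\prod_v\tG_v$ over $\cM_\Gamma$. Every component of $\tG_v$ has relative dimension at least the adjusted Brill--Noether number $\rho_v$. The \emph{defect} $\rho-\sum_v\rho_v$ is nonnegative, and is zero exactly for refined profiles.

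Let $X=\bigcup C_v$ have dual tree $\Gamma$. Take a versal deformation over a base $S$, with smoothing parameters $t_e$. For each $v$, consider the proper $S$-scheme of pairs $(\cL_v,V_v)$, where $\cL_v$ has its degree $d$ concentrated at $v$ and $V_v$ is an $(r+1)$-dimensional space of sections. Twisting identifies the Picard schemes involved; form the fiber product over this common Picard scheme. Over smooth curves each factor is $\cG^r_{g,d}$. Let $\ol{\cG}$ be the scheme-theoretic closure of the diagonal.

Where all $t_e$ vanish, restricting each $(\cL_v,V_v)$ to $C_v$ is a monomorphism, and it sends points of $\ol{\cG}$ to limit linear series. A component $Z$ of $\cG^r_{g,d}$ has a closure $\ol Z\subseteq\ol{\cG}$, and so it determines a closed set $Z_\Gamma$ of limit linear series, the \emph{limits} of $Z$. A limit of limits of $Z$ is again a limit of $Z$. We use three standard facts.
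\begin{enumerate}
\item[(L1)] $Z$ has a limit on every curve of compact type in the closure of its image.
\item[(L2)] At every point of $Z_\Gamma$, its relative dimension over $\cM_\Gamma$ is at least the relative dimension of $Z$, and its fiber dimension is at least the generic fiber dimension of $Z$.
\item[(L3)] (Regeneration \cite[\S3]{eh86}; see also \cite[\S5]{pfl}.) A refined limit linear series at which every $\tG_v$ has relative dimension $\rho_v$ is a limit of linear series on smooth curves. The same holds with ramification imposed at marked points.
\end{enumerate}

We also need a local equation. Write a node as $xy=t$, where $x$ is the coordinate on $C_1$ and $y$ is the coordinate on $C_2$. Near the node, $\cL_2$ is identified with $x^d\cL_1$. For an $(r+1)$-element set $I\subseteq\{0,\dots,d\}$, let $\|I\|$ be the sum of its elements. Let $P_I$ be the determinant of the coefficients of $x^i$, for $i\in I$, in a basis of $V_1$. Let $Q_I$ be the determinant of the coefficients of $y^{d-i}$ in a basis of $V_2$. Over smooth curves $V_1=x^dV_2$, and $x^dy^{d-i}=t^{d-i}x^i$. Therefore
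\begin{equation}\label{eq:plucker}
t^{\|I\|}P_IQ_J=t^{\|J\|}P_JQ_I\quad\text{on }\ol{\cG}.
\end{equation}

\subsection{Tame curves}

Linear series with prescribed ramification have the expected dimension on $\PP^1$ with any distinct marked points \cite{eh83}, and on a general marked curve of any genus \cite[Theorem 4.5]{eh86}. Choose the open sets $\cU_{h,m}$ of Theorem \ref{thm:degen} so that this holds on all of their members, for our $r$ and $d$.

\begin{defn}
A smooth marked curve is \emph{tame} if it is rational or lies in $\cM_{1,1}$, $\cM_{2,1}$, $\cN$, or some $\cU_{h,m}$. A curve of compact type is tame if all of its components are.
\end{defn}

\begin{lemma}\label{lem:tameDim}
Over tame curves, every component of $\tG_v$ has relative dimension $\rho_v$. It dominates $\cM_{g_v,n_v}$, or the Weierstrass divisor in $\cM_{2,1}$ or $\cM_{3,1}$, or the hyperelliptic divisor in $\cM_{3,1}$.
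\end{lemma}

\begin{proof}
For rational curves and for $\cU_{h,m}$ this follows from the results just quoted. So consider tame once-marked curves $(C,p)$ of genus $h\leq3$. For a line bundle $\cL$, let $w=\sum_nh^1(\cL(-np))$, where $n$ runs over the orders at $p$ of rational sections that are regular elsewhere. The subspaces of $H^0(\cL)$ with vanishing sequence $(a_0,\dots,a_r)$, if there are any, form an affine space of dimension
$$\sum_i\big(h^0(\cL(-a_ip))-(r+1-i)\big)=\rho_v-h+\sum_ih^1(\cL(-a_ip))\leq\rho_v-h+w.$$
It suffices to show that each value of $w$ occurs in codimension at least $w$ in the universal Picard variety, with equality only on loci that dominate one of the listed spaces.

Let $M$ be the twist of $\cL$ by a multiple of $p$ that has degree $h-1$. If $h^0(M)=0$, then $w=0$. If $h^0(M)=2$, then $h=3$, $M$ is a $g^1_2$, and $p$ is not a Weierstrass point. Here $w=4$, and this occurs in codimension $4$, over the hyperelliptic divisor.

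If $h^0(M)=1$, let the sections of $M$ and $K_C\otimes M^{-1}$ vanish to orders $i,j\leq h-1$ at $p$. Then $w=1+i+j$. If $ij=0$, such $M$ form a family of dimension at most $h-w$ on each $(C,p)$. If $h=3$ and $i=j=1$, there are finitely many $M$, because $|K_C-2p|$ is a single divisor. If $i+j=h$, there are finitely many $M$, and $p$ is a Weierstrass point. The only other case is $h=3$ and $i=j=2$, which is excluded from $\cN$.
\end{proof}

\begin{lemma}\label{lem:tameLimit}
Suppose that a component $Z$ has a limit $L\in Z_\Gamma$ on a tame curve.
\begin{enumerate}
\item $Z$ has relative dimension $\rho$. Each component of $Z_\Gamma$ through $L$ is the closure of a product $\prod A_v$ of components $A_v\subseteq\tG_v$, for a refined profile.
\item If $\Gamma'$ is obtained from $\Gamma$ by contracting edges, then $L$ is a limit of points of $Z_{\Gamma'}$.
\item Suppose $L$ has defect $1$, at a node joining $C_1$ and $C_2$. Then $Z_\Gamma$ has a component whose refined profile agrees with that of $L$ everywhere except on the $C_2$ side of this node.
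\end{enumerate}
\end{lemma}

\begin{proof}
Over tame curves, a profile of defect $\epsilon$ has relative dimension $\rho-\epsilon$. With (L2), this gives (1). It also shows that near $L$ the functions $t_e$ together cut the dimension of $\ol Z$ by the number of edges. So each subset of them cuts it by the size of the subset, which gives (2).

For (3), let the vanishing sequences at the node be $J$ on $C_1$ and $d-I$ on $C_2$, so that $\|J\|=\|I\|+1$. Then $P_J$ and $Q_I$ are units at $L$, and \eqref{eq:plucker} says that $P_IQ_J$ is a unit times $t$. So $P_I$ and the parameters of the other nodes cut out a subset of $Z_\Gamma$ through $L$ of relative dimension at least $\rho$. Its general point is refined. By semicontinuity, this point has the ramification of $L$ at the other nodes, and vanishing sequence $I$ or $J$ on $C_1$. Since $P_I=0$, the sequence is $J$.
\end{proof}

Call a refined limit linear series on a tame curve \emph{regular} if each aspect is a smooth point of $\tG_v$.

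\begin{lemma}\label{lem:regular}
A regular limit linear series $L$ is a limit of exactly one component $Z(L)$ of $\cG^r_{g,d}$, and $\cG^r_{g,d}$ is generically smooth along $Z(L)$. If two regular series $L,L'$ are members or limits of one irreducible family of refined series on tame curves, then $Z(L)=Z(L')$.
\end{lemma}

\begin{proof}
By (L3), $L$ lies in $\ol{\cG}$, which has dimension at least $\dim S+\rho$ there. At a node, let $J$ be the vanishing sequence on $C_1$. Both $P_J$ and $Q_J$ are units. By \eqref{eq:plucker}, $t$ divides $P_I$ when $\|I\|<\|J\|$, and divides $Q_I$ when $\|I\|>\|J\|$. These functions include local equations for the two ramification conditions. So the subscheme of $\ol{\cG}$ defined by all the $t_e$ embeds, near $L$, in $\prod\tG_v$. The tangent space of $\ol{\cG}$ at $L$ therefore has dimension at most $\dim S+\rho$, and $\ol{\cG}$ is smooth at $L$.

For the last statement, (L3) shows that the family is covered by the finitely many closed sets $Z_\Gamma$. It therefore lies in one of them.
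\end{proof}

\subsection{Labels}

Each node cuts a curve of compact type into two \emph{branches}. Suppose that one has genus $h$, and that a refined series has ramification $(\alpha_0,\dots,\alpha_r)$ on the opposite side of the node. The \emph{label} of the branch is the nonincreasing sequence
$$\nu=(h-\alpha_0,\dots,h-\alpha_r),$$
written without trailing zeros. If the branch is a smooth tail, its own aspect has vanishing orders $d-h-j+\nu_j$ for $0\leq j\leq r$, and $\rho_v=h-|\nu|$. By Riemann--Roch, $\nu\leq(1,0,\dots,0)$ termwise for such a tail of genus $1$, and $\nu\leq(2,1,0,\dots,0)$ in genus $2$. We name three kinds of tail.
\begin{center}
\begin{tabular}{lccl}
name & genus & label & vanishing on the opposite side\\ \hline
$E$-tail & $1$ & $(1)$ & $(0,2,3,4,\dots)$, a cusp\\
$W$-tail & $2$ & $(2,1)$ & $(0,2,4,5,\dots)$\\
empty tail & $1$ & $\emptyset$ & $(1,2,3,4,\dots)$, a base point
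\end{tabular}
\end{center}

\begin{lemma}\label{lem:pieces}\leavevmode
\begin{enumerate}
\item For each of these three tails, $\tG_v$ is smooth and irreducible.
\item For a three-pointed rational curve with $\rho_v=0$, $\tG_v$ is smooth.
\item For a tail of genus $3$ with label $(2,1)$, $\tG_v$ is irreducible, and it is dominant and generically finite over $\cM_{3,1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) and (3), the series is complete and nonspecial once its base point at $p$ is removed, so it is determined by $\cL$. For an empty tail, $\tG_v$ is open in the universal Picard variety. For $E$- and $W$-tails, the highest vanishing order forces $\cL\cong\cO(dp)$, also in families. In genus $1$ there is no further condition. In genus $2$, the remaining condition $h^0(2p)=2$ is the vanishing of the canonical Wronskian. This defines the Weierstrass divisor, which is irreducible and \'etale over $\cM_2$.

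Part (2) follows from the transversality of Schubert conditions imposed at distinct real points of $\PP^1$ \cite{mtv}.

The space in (3) is the locus $i=j=1$ in the proof of Lemma \ref{lem:tameDim}. Over nonhyperelliptic curves, it parameterizes plane quartics with a line section $2p+x+x'$, where $x,x'\neq p$ are ordered. These are linear conditions on the quartic, so this part is irreducible. It is dominant with finite fibers. The part over hyperelliptic curves has dimension at most $6$, and every component has dimension at least $7$.
\end{proof}

Empty tails can be moved freely, as follows. Let $L$ be a refined limit $g^r_{d-1}$ on a curve of genus $g-1$, and let $x$ be a smooth unramified point. Attach an empty tail at $x$, and give each aspect one more base point, at the point of its component nearest to $x$. The result is a refined limit $g^r_d$ of genus $g$, denoted $L_x$, in which the old nodes keep their labels.

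As $x$ tends to a node from either side, $L_x$ tends to a refined series, which we also denote $L_x$. It has a new three-pointed rational component carrying the empty tail. The aspect there is a monomial series with a base point added, and has $\rho_v=0$. If the node is that of a $W$-tail, the two tails then form a branch of genus $3$ with label $(2,1)$.

\section{Degeneration to a star}\label{sec:star}

A \emph{star} is a smooth rational curve, the \emph{spine}, with smooth tails of genus $1$ and $2$ attached. Every star is tame. We index the spine by $v=0$.

\begin{prop}\label{prop:star}
Let $Z$ be a component of $\cG^r_{g,d}$ whose image has codimension $c$, where $1\leq c\leq\frac13g-1$. Then $c=-\rho$ and $Z$ is dimensionally proper. Moreover, for some star $\Gamma$, the set $Z_\Gamma$ contains a product $\prod A_v$ of components with $c$ $W$-tails and $g-2c$ $E$-tails.
\end{prop}

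\begin{proof}
\emph{Step 1: reaching a star.} By Theorem \ref{thm:degen} and Lemma \ref{lem:tameLimit}(1), $Z$ has relative dimension $\rho$, and its limits include a product $\prod A_v$ on curves of the type in that theorem. The images of the $A_v$ are listed in Lemma \ref{lem:tameDim}.

The closures of the hyperelliptic and Weierstrass divisors of $\cM_{3,1}$ both contain every curve $(E\cup W,p)$ where $E$ is elliptic, $p\in E$, and $W$ has genus $2$ and is attached at a Weierstrass point. This follows from admissible covers. For the Weierstrass divisor, combine the hyperelliptic map of $W$ with a function on $E$ that has polar divisor $3p$ and is critical at the node. Now let $p$ tend to the node. Degenerate also the component from $\cU_{h,m}$ to a rational curve with elliptic tails.

By (L1), $Z$ has a limit on a tree of rational curves with tails of genus $1$ and $2$, at most $c$ of which have genus $2$. By Lemma \ref{lem:tameLimit}(2), $Z_\Gamma\neq\emptyset$ for the star $\Gamma$ with these tails.

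Let $f=\rho+c$ be the generic fiber dimension of $Z$. For any component of $Z_\Gamma$, the generic fiber dimension is $\rho$ plus the number of factors $A_v$ that lie over the Weierstrass divisor. By (L2) this is at least $f$. So there are exactly $c$ tails of genus $2$, and they are attached at Weierstrass points in every component of $Z_\Gamma$.

\emph{Step 2: the tails.} Choose a component of $Z_\Gamma$ with $\rho_0$ maximal. We claim that the factors $A_v$ of the tails are generically finite over their images.

On a fixed tail $(T,p)$, the series with constant ramification at $p$ contain no complete curve. Indeed, along such a curve the ramification divisor on the affine curve $T\setminus p$ would be constant. Then $\cL^{r+1}$, and hence $\cL$, would be constant, and the subspace of sections would move in an affine Schubert cell.

So if the claim fails, the ramification on some tail jumps at its node somewhere on our component. The jump locus is locally defined by one equation, so it has codimension $1$, and its general point has defect $1$. Apply Lemma \ref{lem:tameLimit}(3) with $C_1$ the tail. This gives a component with larger $\rho_0$, a contradiction.

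Thus $\rho_v=0$ on the elliptic tails and $\rho_v=-1$ on the others. By the bounds on labels, they are $E$-tails and $W$-tails, and $\rho_0=f$. It remains to show that $f=0$. Suppose that $f>0$.

\emph{Step 3: removing a box from a tail.} Let $K$ be the closure, in the Grassmannian of $H^0(\cO_{\PP^1}(d))$, of a component of a general fiber of $A_0$. It has dimension $f$. For general $V\in K$, record the image of $V$ modulo $\mathfrak m^2$ at each $E$-tail, and modulo $\mathfrak m^4$ at each $W$-tail. These images are lines with vanishing order $0$ and planes with vanishing orders $0,2$. So they define a rational map from $K$ to an affine space.

This map is not constant. Otherwise, let $V'$ be the span of all $V\in K$, and write $\dim V'=a+s$ with $s\geq1$. Then $V'$ has the same images. It therefore has ramification weight at least $a+s-1$ at each $E$-tail, and at least $2(a+s)-3$ at each $W$-tail. The Pl\"ucker formula gives
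$$0\leq g+c-(a+s)(b+s)=f-as-s(b+s).$$
But $f\leq as$, since $K$ lies in the Grassmannian of $V'$. This is a contradiction.

So the map has a pole along a divisor in the normalization of $K$. Along this divisor one of the recorded vanishing orders increases, and a general point of it gives a point of $Z_\Gamma$ of defect $1$. Apply Lemma \ref{lem:tameLimit}(3) with $C_1$ the spine. We obtain a component of $Z_\Gamma$ with $\rho_0=f-1$, in which one tail has lost a box from its label and the others are unchanged.

\emph{Step 4: the contradiction.} If that tail has genus $2$, its label is $(2)$ or $(1,1)$. Its aspect is then determined by $(T,p)$: it is complete apart from its base point, with line bundle $\cO(dp)$ or $K_T((d-2)p)$. So the new component has fiber dimension $f-1$, contrary to (L2).

Otherwise the tail is empty. A general member of the new component has the form $L_x$, with $x$ free to move on the spine. Move $x$ to a $W$-tail, which exists because $c\geq1$. By Lemma \ref{lem:tameLimit}(2), we may smooth the two nodes inside the resulting branch of genus $3$. This gives a refined limit of $Z$ on a spine with $\rho_0=f-1$, carrying $E$-tails, $W$-tails, and one smooth tail of genus $3$ with label $(2,1)$.

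By Lemma \ref{lem:pieces}(3), every factor of this profile has the expected dimension. So the component of limits through this point is a full product. By the same lemma, its generic fiber dimension is $f-1$. This again contradicts (L2).
\end{proof}

\section{Sorting Weierstrass tails}\label{sec:sort}

In this section $k=-\rho$ is positive, and $e=g-2k$.

\subsection{Fillings}

A \emph{comb} is a chain $R_1,\dots,R_m$ of smooth rational curves, with an auxiliary marked point at each end and one tail attached to each $R_i$. A \emph{filling} is a refined limit linear series on a comb with $k$ $W$-tails and $e$ $E$-tails.

In a filling, the tails contribute $-k=\rho$ to the sum of the adjusted Brill--Noether numbers. By the Pl\"ucker formula, each $R_i$ therefore has $\rho_v=0$ and no ramification away from the nodes. By Lemma \ref{lem:pieces}, every filling $F$ is regular, and $Z(F)$ does not depend on the moduli of the tails.

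Let $\nu^i$ be the label of the branch formed by $R_1,\dots,R_i$ and their tails. The conditions at the two ends correspond to $\nu^0=\emptyset$ and $\nu^m=(b^a)$, the $a\times b$ rectangle. If the tail on $R_i$ has label $\theta$, then the number of possible aspects on $R_i$ is the Littlewood--Richardson coefficient $c^{\nu^i}_{\nu^{i-1},\theta}$. Indeed, passing from ramification sequences to labels dualizes the corresponding representations of $\operatorname{GL}_a$ and twists them by powers of the determinant.

Call a skew shape a \emph{brick} if it has three boxes, not all in one row or all in one column. The coefficient above is nonzero exactly when $\nu^i/\nu^{i-1}$ is a single box, for $\theta=(1)$, or a brick, for $\theta=(2,1)$.

Conversely, every chain of partitions from $\emptyset$ to $(b^a)$ whose steps are $k$ bricks and $e$ boxes comes from a filling, and the aspects on the $R_i$ may be chosen independently. The required ramification sequences are admissible, because they increase along the chain from $(0,\dots,0)$ to $(d-r,\dots,d-r)$. If we fix the three labels at $R_i$ and change the genera of the branches or the degree, the aspects change only by base points at the three special points. We identify aspects in this way.

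\subsection{Two moves}

\begin{lemma}\label{lem:move1}
Let $L$ be a regular series. Consider a subtree of rational components, each with $\rho_v=0$, whose remaining special points are two \emph{ends} and the nodes of $n$ $E$-tails. Let $L'$ be a regular series obtained by replacing this subtree and its aspects by another such, with $n$ $E$-tails and the same ramification at the ends. Then $Z(L)=Z(L')$.
\end{lemma}

\begin{proof}
By (L3), the series on each subtree is a limit of series on $\PP^1$ having the given ramification at $0$ and $\infty$, $n$ cusps, and no other ramification. By Lemma \ref{lem:regular}, it suffices to show that these series form an irreducible family. The cusps may be left unordered, since we can attach the same tail at each.

Remove the base points and pass to the dual curve. This operation is an involution, and it reverses the sequence of differences of consecutive vanishing orders at every point. So it identifies our family with a family of series that have prescribed ramification at $0$ and $\infty$ and only simple ramification elsewhere. The latter is an open subset of a Richardson variety, and is irreducible.
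\end{proof}

In particular, the boxes belonging to consecutive $E$-tails of a filling can be reordered in any admissible way without changing $Z(F)$. This is a version of the monodromy in \cite{eh87}. The second move transfers a Weierstrass tail from one brick to another.

\begin{lemma}\label{lem:move2}
Let $F$ be a filling with three consecutive $E$-tails whose boxes form a brick $\tau$, and a $W$-tail with brick $\tau'$. Let $F'$ be any filling with a $W$-tail for $\tau$, three $E$-tails for $\tau'$, and all other steps and aspects as in $F$. Then $Z(F)=Z(F')$.
\end{lemma}

\begin{proof}
Let $L$ be the refined limit $g^r_{d-1}$ on a comb of genus $g-1$ that has $W$-tails for both $\tau$ and $\tau'$, with aspects taken from $F'$ and $F$ respectively. As $x$ moves along one component of the chain, $L_x$ moves in an irreducible family of refined series on tame curves. When $x$ is a node, $L_x$ is regular. By Lemma \ref{lem:regular}, $Z(L_x)$ is the same for all nodes $x$.

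Let $x$ be the node of the tail for $\tau$. Then $L_x$ has a branch of genus $3$ with label $(2,1)$. Replace it by a branch made of two rational components and three $E$-tails, corresponding to $(1)\subset(2)\subset(2,1)$. By (L3), both branches are limits of the irreducible space in Lemma \ref{lem:pieces}(3). So the new series, which is regular, has the same component as $L_x$. It differs from $F$ by a replacement as in Lemma \ref{lem:move1}, with $n=3$. Hence $Z(L_x)=Z(F)$. The same argument at the tail for $\tau'$ gives $Z(L_x)=Z(F')$.
\end{proof}

\subsection{The sorting procedure}

A filling is \emph{in position $j$} if its tails are, in order, $j$ $W$-tails, $e$ $E$-tails, and $k-j$ $W$-tails. Its \emph{window} is the skew shape $\mu'/\mu$ formed by the boxes of the $E$-tails. An \emph{initial} brick of a skew shape is one that can be added to its inner partition, and a \emph{final} brick is one that can be removed from its outer partition.

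Lemmas \ref{lem:move1} and \ref{lem:move2} allow the following operations without changing the component.
\begin{itemize}
\item From position $j<k$, turn any initial brick of the window into a $W$-tail, with any aspect, and absorb the next $W$-tail into the window. The result is in position $j+1$.
\item From position $j>0$, turn any final brick of the window into a $W$-tail, and absorb the preceding $W$-tail into the window. The result is in position $j-1$.
\end{itemize}

A skew shape with at least three boxes, not all in one row or column, has an initial brick. Indeed, if it has two minimal boxes, take these and any box that can follow them. If it has only one, it is a translate of a partition containing $(2,1)$. By symmetry it also has a final brick.

\begin{prop}\label{prop:sort}
If $e\geq\max\{a,b\}+3$, then $Z(F)=Z(F')$ for any two fillings $F,F'$ in position $k$.
\end{prop}

\begin{proof}
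Suppose that the first $j<k$ bricks of $F$ and $F'$ agree, along with their aspects. We modify $F$ so that the first $j+1$ agree. Let $\nu$ be the union of the first $j$ bricks, and let $\tau$ be the next brick of $F'$.

We first move $F$ from position $k$ to position $j$, keeping $\tau$ inside the outer partition $\mu'$ of the window. At a position greater than $j$ we have $\mu\supsetneq\nu$. The set $\mu\cup\tau=\mu\cup(\nu\cup\tau)$ is a partition, and we need a final brick of
$$\sigma=\mu'/(\mu\cup\tau).$$
This shape has at least $e-3\geq\max\{a,b\}$ boxes.

Suppose $\sigma$ lies in one row. Then it is a full row of the rectangle, and $\tau$ is disjoint from $\mu$. So $\mu\cup\tau$ is the rectangle formed by the earlier rows. The last box of that rectangle is not in the smaller partition $\mu$, so it is in $\tau$. The partition $\nu\cup\tau$ then contains the whole of $\mu\cup\tau$, which contradicts $|\nu|<|\mu|$. Likewise $\sigma$ does not lie in one column. So it has a final brick.

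On reaching position $j$, the window has inner partition $\nu$ and contains $\tau$. Move to position $j+1$ using $\tau$, with the aspect it has in $F'$. Since $e>\max\{a,b\}$, every window has an initial brick, so we can continue to position $k$.

By induction we can make all $k$ bricks and their aspects agree. Lemma \ref{lem:move1} then finishes the proof.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For $r=1$ the space $\cG^1_{g,d}$, if nonempty, is smooth, irreducible and dimensionally proper \cite[Chapter XXI]{acg}. So assume $r\geq2$. Let $Z$ be a component whose image has codimension $c\leq\frac13g-1$.

If $\rho\geq0$, then $c=0$ by Proposition \ref{prop:star}. The dominant component is unique, dimensionally proper and generically smooth \cite{fl,gieseker,eh87}.

If $\rho<0$, then $c\geq1$ by the Brill--Noether theorem. By Proposition \ref{prop:star}, $c=k=-\rho$ and $Z$ is dimensionally proper. The spine factor in that proposition dominates its moduli space. Add two marked points and degenerate the spine to a chain, with the $W$-tails first. The tails contribute $\rho$ to $\sum\rho_v$, and each rational component contributes at least $0$. So the limit is refined, and it is a filling $F$ in position $k$. Thus $Z=Z(F)$, and $Z$ is generically smooth by Lemma \ref{lem:regular}.

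Suppose $a,b\geq4$. From $3k\leq g-3$ and $g=ab-k$ we get $4k\leq ab-3$. Hence
$$e=ab-3k\geq\tfrac14ab+\tfrac94>\max\{a,b\}+2,$$
and $Z$ is unique by Proposition \ref{prop:sort}.

Suppose instead that $\min\{a,b\}\leq3$. A general member of $Z$ is complete, since $Z$ is a generically finite component. By Serre duality we may assume $r\leq2$, and only $r=2$ remains.

If a general member of $Z$ is not birational onto its image, then the curve is a cover of degree $m$ of another curve, where $2\leq m\leq\frac12d$. Covers of irrational curves have codimension at least $g-1$ in $\cM_g$. Covers of $\PP^1$ have codimension at least $g-2m+2\geq b$, and $b>\frac13g$ because $\rho<0$. Both cases contradict the bound on $c$.

So a general member is birational. The integral plane curves of degree $d'$ and geometric genus $g$ form an irreducible family of dimension $3d'+g-1$ \cite{harris}. Birational series with $\delta$ base points therefore form a family of dimension $3d+g-9-2\delta$. Since $\dim Z=3d+g-9$, we have $\delta=0$, and $Z$ is the closure of this irreducible family.
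\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
A dimensionally proper component exists by \cite[Theorem A]{pfl}, since $\rho\geq-g+3$. Its image has codimension $-\rho\leq\frac13g-1$. By Theorem \ref{thm:B}, it is unique and generically smooth. Every component of $\cM^r_{g,d}$ has codimension at most $-\rho$ \cite[Theorem 0.1]{steffen}, and is the image of a component of $\cG^r_{g,d}$. By Theorem \ref{thm:B} again, it is the image of this one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
An expected maximal locus has $a\leq b$ and $-\rho\leq a$. If $a\leq4$, then $-3\rho\leq12\leq g-3$. If $a\geq5$, then $g=ab+\rho\geq a^2-a\geq3a+3$, so again $-3\rho\leq g-3$. The locus is therefore irreducible by Theorem \ref{thm:A}.

Every Brill--Noether locus with $\rho<0$ lies in an expected maximal one, by adding and subtracting points and applying Serre duality. For $g\geq10$, no expected maximal locus contains another, by a theorem of Auel, Haburcak and Knutsen \cite[Theorem 1]{ahk}.
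\end{proof}

\end{document}
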